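# Finitely many non-simple Jacobians in a hyperelliptic pencil

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be squarefree of degree $2g$, and let $A_t$ be the Jacobian of $y^2=f(x)(x-t)$. Ellenberg, Elsholtz, Hall and Kowalski proved, ineffectively, that $A_t$ is geometrically simple for all but finitely many $t$ in a given finitely generated field. For $g\ge3$ we prove that $\operatorname{End}(A_t)=\mathbb Z$ for all but finitely many *complex* $t$. If $f$ has integer coefficients of size at most $F$, the number of complex exceptions is $O_{g,\varepsilon}((\log 2F)^\varepsilon)$. For $g\ge2$ we bound the height of an exceptional parameter effectively and polynomially in its degree and in the height of $f$. We also show that no absolute constant bounds the number of complex exceptions, which answers a question of those authors.

## 1. Introduction

Let $g\ge2$ and let $f\in\mathbb C[x]$ be squarefree of degree $2g$. For $f(t)\ne0$, let $A_t$ be the Jacobian of
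$$C_t:\quad y^2=f(x)(x-t).$$
All endomorphism rings are geometric. Put
$$\Sigma_f=\{t\in\mathbb C: f(t)\neq0,\ \operatorname{End}(A_t)\ne\mathbb Z\}.$$
This set contains every $t$ for which $A_t$ is not simple. We write $h$ for the absolute logarithmic Weil height, and $h(f)$ for the projective height of the coefficient vector of $f$.

### Previous results

Ellenberg, Elsholtz, Hall and Kowalski [EEHK] proved that $\Sigma_f\cap K$ is finite for every finitely generated field $K$. Their proof uses the Mordell conjecture and gives no height bound. They also gave a sieve bound, polynomial in $\log B$, for the number of non-simple fibres with $t$ in a number field and of height at most $B$. See [Ma] and [Fu] for other bounds of this shape. For $f$ over a number field, Ellenberg–Hall–Kowalski [EHK] and Cadoret–Tamagawa [CT] extended finiteness to parameters of bounded degree, again ineffectively. Zarhin [Za] showed that $\Sigma_f\cap K$ is empty if $2g>8$ and $f$ has symmetric or alternating Galois group over $K$.

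For $g\geq 3$, it is pointed out in [EEHK] that finiteness of the whole set $\Sigma_f$ is not obvious. It is a case of the Zilber–Pink conjecture for curves in $\mathcal A_g$. André's $G$-function method [An] has given cases of that conjecture for curves with a completely multiplicative degeneration (Daw–Orr [DO]). It has also treated fibres with a CM factor, given a degeneration of toric rank at least two (Urbanik [Ur]). Every degeneration of our pencil has toric rank one. Recent preprints treat curves in $\mathcal A_2$ [OAI] and in $Y(1)^3$ [Pa] without a boundary hypothesis. None of these results gives the finiteness of $\Sigma_f$.

### New results

**Theorem A.** *If $g\ge3$, then $\Sigma_f$ is finite for every squarefree $f\in\mathbb C[x]$ of degree $2g$.*

**Theorem B.** *If $g\ge3$ and $f$ has coefficients in a number field $K$, then for every $\varepsilon>0$,*
$$\#\Sigma_f\le c(g,\varepsilon)\,\big([K:\mathbb Q]\,(1+h(f))\big)^{\varepsilon}.$$

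**Theorem C.** *Let $g\ge2$. There are effectively computable constants $c,\kappa$, depending only on $g$, with the following property. If $f$ has coefficients in a number field $K$ and $t\in\Sigma_f$ is algebraic, then*
$$h(t)\le c\,\big([K(t):\mathbb Q]\,(1+h(f))\big)^{\kappa}.$$

Theorem C makes the finiteness theorems of [EEHK] and [EHK] effective for this pencil over number fields. We do not compute its constants.

For odd $g$, an abelian $g$-fold with endomorphism ring $\mathbb Z$ has Mumford–Tate group $\mathrm{GSp}_{2g}$ [Ri]. So for odd $g\geq 3$, Theorem A is the full Zilber–Pink conjecture for these curves in $\mathcal A_g$.

Question 2 of [EEHK] asks whether, for $g\ge3$, an absolute constant bounds the number of complex $t$ with $A_t$ non-simple. The answer is no.

**Proposition D.** *For $f=(2x+1)^{2g}-x^{2g}$, the Jacobian $A_t$ is non-simple at each of the $g$ points $t=2/(\zeta-4)$ with $\zeta^g=-1$.*

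*Proof.* In the coordinate $z=2+1/x$, the branch points of $C_t$ are the $2g$-th roots of unity, $2$, and $\zeta/2$. The involution $z\mapsto\zeta/z$ permutes them and fixes none of them. Choose a coordinate $w$ in which this involution is $w\mapsto-w$. The curve becomes $y^2=G(w^2)$ with $G$ squarefree of degree $g+1$. It maps onto $y^2=G(u)$, whose genus $\lfloor g/2\rfloor$ lies strictly between $0$ and $g$. ∎

We do not decide whether $\#\Sigma_f$ is bounded in terms of $g$ alone, and we do not treat positive characteristic.

### Method

The main observation is that the Hodge bundle of the pencil is projectively trivial. As a result, a small endomorphism of $A_t$ has a matrix, in the basis $x^i\,dx/y$, whose height is only *logarithmic* in $h(t)$ (§3). From this matrix we extract a root $a$ of $f$ and a nonzero algebraic number $\beta$ of small height.

At every place where $t$ is close to $a$, the number $\beta$ is close to a complex or $p$-adic period of the fixed curve $y^2=f(x)/(x-a)$ (§4). A transcendence measure limits how close it can be (§5). Summing over the places gives Theorem C (§6). The Pila–Zannier strategy then gives Theorems A and B (§7).

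Studying the places where a special fibre is near a degenerate one goes back to André [An]. Section 5 uses Laurent's interpolation determinants, the Anderson–Baker–Coates use of addition laws, and the extremal subgroup of Philippon–Waldschmidt [PW]. Its $p$-adic case is a quantitative, higher-dimensional relative of Bertrand's theorem on Tate curves [Be].

## 2. Notation and tools

In §§2–6, the letters $c,\kappa$ and all implied constants are positive, effective, and depend only on $g$. They may change from line to line.

Let $L$ be a number field of degree $d$. At a place $v$, the absolute value $|\cdot|$ extends the usual real or $p$-adic one. Let $\mathbb C_v$ be the completed algebraic closure of $L_v$, and put $w_v=[L_v:\mathbb Q_v]/d$. Thus $h(x)=\sum_v w_v\log^+|x|_v$, and Liouville's inequality reads $|\log|x|_v|\le d\,h(x)$ for $x\in L^\times$. For a vector, matrix or polynomial, $|\cdot|$ is the largest absolute value of a coefficient.

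Let $A/L$ be a principally polarized abelian variety of dimension bounded in terms of $g$. Assume that $A$ is semistable and that all its endomorphisms are defined over $L$. Let $h_A$ be the maximum of $1$ and its Faltings height. Put $\|\alpha\|^2=\operatorname{Tr}(\alpha^\dagger\alpha\mid H_1)$, where $\dagger$ is the Rosati involution. We use three standard estimates.

* **(F1)** If $A$ is the Jacobian of $y^2=F(x)$, then $h_A\ll1+h(F)$. This follows from the comparison of the Faltings and theta heights [Paz].
* **(F2)** $\operatorname{End}(A)$ has a $\mathbb Z$-basis whose elements satisfy $\|\alpha\|\ll(dh_A)^\kappa$ ([MW]; see [GR] for explicit dependence on $d$).
* **(F3)** At each archimedean place, every nonzero period has squared length $\gg(dh_A)^{-1}$ for the Riemann form (Masser's matrix lemma; see [Au]).

At each place we define a subgroup $\Lambda_v(A)\subset\operatorname{Lie}(A)\otimes\mathbb C_v$ of *cycles*, together with norms on cycles and on differentials.

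**Archimedean places.** Let $\Lambda_v(A)$ be $(2\pi i)^{-1}$ times the period lattice, so that $\omega(\lambda)=(2\pi i)^{-1}\int_\lambda\omega$. Differentials carry the $L^2$ norm. The Lie algebra carries the dual norm, which is a constant multiple of the norm given by the Riemann form.

**Finite places.** The unit ball for differentials consists of those that extend to the Néron model. By semistability this norm is unchanged by finite extensions of $L_v$.

Let $\widetilde A\to A^{\rm an}$ be the Raynaud uniformization over $\mathbb C_v$. Here $\widetilde A$ is an extension of an abelian variety with good reduction by a torus. Let $\Lambda_v(A)$ be the cocharacter lattice of this torus, embedded in the Lie algebra by $\lambda^*\omega=\omega(\lambda)\,dq/q$. The monodromy pairing on the character lattice is positive definite, takes values in $\log|L_v^\times|$, and makes $\alpha^\dagger$ adjoint to $\alpha$. We give $\Lambda_v(A)\otimes\mathbb R$ the dual Euclidean norm. We need two further standard facts.

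* **(F4)** ([BL], [BR], [CI].) Let $A=\operatorname{Jac}(C)$. Take a semistable vertex set of $C^{\rm an}$, that is, a finite set of type 2 points whose complement consists of open discs and finitely many open annuli. Let $\Gamma$ be its graph. The edges are the annuli, and the length of an edge is its logarithmic modulus. The character lattice is $H_1(\Gamma,\mathbb Z)$, with quadratic form $\sum_e n_e^2\operatorname{len}(e)$, and $\Lambda_v(A)=H^1(\Gamma,\mathbb Z)$. With a suitable sign convention, the class $\lambda_e$ of an oriented edge satisfies $\omega(\lambda_e)=\operatorname{Res}_e\omega$.
* **(F5)** ([BL], [Gu, §4].) The pullback to $\widetilde A$ of a line bundle on $A$ comes from the quotient with good reduction. Its canonical metric is the model metric from that quotient, multiplied by $\exp(-\mathfrak q\circ\operatorname{trop})$. Here $\mathfrak q$ is a quadratic polynomial on $\Lambda_v(A)\otimes\mathbb R$. For $k$ times the principal polarization, its quadratic part is $\frac k2\|\cdot\|^2$.

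In (F4), $\lambda_e(q)$ is the line bundle obtained by cutting the trivial bundle along $e$ and regluing by $q$, and the residue formula is Serre duality. The formula for the quadratic form gives $\|\lambda_e\|^2\le1/\operatorname{len}(e)$.

**Lemma 1.** *At every place, $\|\alpha\lambda\|\le\|\alpha\|\,\|\lambda\|$, and the covering radius of $\Lambda_v(A)$ is $\ll(dh_A)^{1/2}$.*

*Proof.* The operator $\alpha^\dagger\alpha$ is self-adjoint with eigenvalues in $[0,\|\alpha\|^2]$. This gives the first claim.

Nonzero vectors of the dual lattice have squared length $\gg(dh_A)^{-1}$. At a finite place this holds because positive elements of $\log|L_v^\times|$ are at least $(\log2)/d$. At an archimedean place it follows from (F3) and the principal polarization. The second claim now follows from the transference theorem of the geometry of numbers. ∎

## 3. Endomorphisms have matrices of small height

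In §§3–6 we prove Theorem C. We may assume $f=\prod_{i=1}^{2g}(x-a_i)$. Put $H=1+h(f)$, $C=C_t$ and $A=A_t$.

Let $L$ be generated over $K$ by $t$, the $a_i$, the numbers $\sqrt{f'(a_i)}$, and the $15$-torsion of $A$ and of the Jacobians of the curves $y^2=f(x)/(x-a_i)$. Then $d=[L:\mathbb Q]\ll[K(t):\mathbb Q]$. These Jacobians are semistable over $L$ by Raynaud's criterion, and their endomorphisms are defined over $L$ by [Si].

Put
$$c_v=\max(|2|,|2|^{-1})\cdot\max_{i\ne j}\big(1,\ |a_i|,\ |a_i-a_j|^{-1}\big).$$
Then $\sum_v w_v\log c_v\ll H$. We write $U\lesssim V$ for $U\le c_v^\kappa V$. When $c_v=1$, this means $U\le V$. At archimedean places $c_v\geq 2$, so the notation absorbs constants.

If $a_i$ is a root nearest to $x$, every other root satisfies $|x-a_j|\gtrsim\max(1,|x|)$. Hence
$$|f(x)|\gtrsim|x-a_i|\max(1,|x|)^{2g-1}.\tag{1}$$

For $\deg P<g$ put $\omega_P=P(x)\,dx/y$. Put $\ell_v=1$ at finite places, and at archimedean places put
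$$\ell_v^2=1+\log^+|t|+\sum_i\log^+|t-a_i|^{-1}.$$

**Lemma 2.** *At every place,*
$$|P|\lesssim\max(1,|t|)^{1/2}\,\|\omega_P\|\lesssim\ell_v|P|.$$

*Proof.* **Archimedean places.** Up to a constant factor, $\|\omega_P\|^2$ is the integral over $\mathbb C$ of $|P(x)|^2/|f(x)(x-t)|$. Integrating over the unit disc gives the lower bound. By (1), the upper bound reduces to
$$\int_{\mathbb C}\frac{d\,\mathrm{area}(x)}{|x-a_i|\,|x-t|\,\max(1,|x|)}\lesssim\frac{\ell_v^2}{\max(1,|t|)}.$$
After a translation we may take $a_i=0$. For $|t|\le2$ the integral is $\ll1+\log^+|t|^{-1}$. For $|t|>2$, splitting it at $|x|=|t|/2$ shows that it is $\ll(1+\log|t|)/|t|$.

**Finite places, upper bound.** Extend $|\cdot|$ to the function field of $C$, and let $\partial$ be a derivation over the constants with $|\partial\phi|\le|\phi|$ for all $\phi$. Then $|\partial x|\le|x-b|$ for every constant $b$. Using this with $b=a_i,t,0$, together with (1), we get
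$$|\omega_P(\partial)|^2\lesssim|P|^2\,\frac{|\partial x|}{|x-a_i|}\cdot\frac{|\partial x|}{\max(1,|x|)\,|x-t|}\le\frac{|P|^2}{\max(1,|x|,|x-t|)}\le\frac{|P|^2}{\max(1,|t|)}.\tag{2}$$

The Néron differentials are the sections of the dualizing sheaf of a semistable model of $C$ [BLR, Ch. 9]. Their integrality can be tested at the generic points of the special fibre. The model is smooth at such a point, so a local generator $\partial$ of the relative tangent sheaf satisfies $|\partial\phi|\le|\phi|$. Thus (2) gives the upper bound.

**Finite places, lower bound.** Put $F(x)=f(x)(x-t)$. Pass to a finite extension of $L_v$, with valuation ring $\mathcal O$, and choose $x_0\in\mathcal O$ such that $|x_0-b|=\max(1,|b|)$ for every root $b$ of $F$. We may assume that $F(x_0)$ is a square. Then
$$F(x_0+4z)=F(x_0)(1+4G(z)),\qquad G\in z\mathcal O[z].$$
The scheme $u^2+u=G(z)$, with $1+2u$ inverted, is smooth over $\mathcal O$. Its generic fibre maps to $C\subset A$ by $x=x_0+4z$, $y=\sqrt{F(x_0)}\,(1+2u)$. By the Néron mapping property, Néron differentials pull back to integral differentials on this scheme. The pullback of $\omega_P$ is
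$$\frac{4P(x_0+4z)\,dz}{\sqrt{F(x_0)}\,(1+2u)}.$$
Expanding at $z=u=0$ gives
$$|4|^g|P|\le|F(x_0)|^{1/2}\|\omega_P\|\lesssim\max(1,|t|)^{1/2}\|\omega_P\|.\qquad∎$$

For $\alpha\in\operatorname{End}(A)$, define the matrix $M$ by $\alpha^*\omega_P=\omega_{MP}$. We claim that $M$ is non-scalar for some $\alpha$. Otherwise $\operatorname{End}(A)\otimes\mathbb Q$ is a field acting by scalars. Since it is not $\mathbb Q$, it is imaginary quadratic. The complex line through a period is then tangent to an elliptic curve in $A$. So $A$ is not simple, and its endomorphism algebra is not a field, a contradiction.

Put
$$\mathfrak h=H+\log d+\log(2+h(t)).$$
By (F1) and (F2), we can fix $\alpha$ with $M$ non-scalar and $\log\|\alpha\|\ll\mathfrak h$.

The operator $\alpha^*$ has norm at most $1$ at finite places and at most $\|\alpha\|$ at archimedean places. The factor $\max(1,|t|)^{1/2}$ in Lemma 2 cancels, so
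$$|M|\lesssim1\quad(v\text{ finite}),\qquad|M|\lesssim\ell_v\|\alpha\|\quad(v\text{ archimedean}).\tag{3}$$
The archimedean weights sum to $1$, and $\sum_{v\mid\infty}w_v\ell_v^2\ll H+h(t)$. Concavity of the logarithm therefore gives $h(M)\ll\mathfrak h$.

Any $g$ of the $2g$ functionals $P\mapsto P(a_i)$ are linearly independent. If all of them were eigenvectors of the transpose of $M$, then $M$ would be scalar. So there are a root $a$ of $f$ and a monomial $Q_0$ of degree at most $g-2$ such that $P_0=(x-a)Q_0$ satisfies $(MP_0)(a)\ne0$. Fix $b=\sqrt{f'(a)}$ and put $\beta=(MP_0)(a)/b$. We have shown that
$$\beta\in L^\times,\qquad h(\beta)+\log\|\alpha\|\ll\mathfrak h.\tag{4}$$

## 4. Fibres close to a nodal fibre

Put $f_0=f/(x-a)$. Let $C^0$ be the curve $y_0^2=f_0(x)$, of genus $g-1$, and let $B$ be its Jacobian. Put $p^\pm=(a,\pm b)\in C^0(L)$. For $\deg Q\le g-2$ put $\omega^0_Q=Q\,dx/y_0$. At archimedean places, integration as in Lemma 2 gives
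$$|Q|\lesssim\|\omega_Q^0\|\lesssim|Q|.\tag{5}$$

Call $u\in\operatorname{Lie}(B)\otimes\mathbb C_v$ *admissible of size at most $U$* if $\|u\|\le U$ and:

* for finite $v$, we have $u\in\Lambda_v(B)$;
* for archimedean $v$, we have $\exp(2\pi iu)=m_1[p^+-p^-]$ for an integer $m_1$ with $|m_1|\le U$.

**Proposition 3.** *Suppose that $\delta=|t-a|<c_v^{-6}$. Then there is an admissible $u$ of size $\lesssim d\|\alpha\|$ such that*
$$|\beta-\omega^0_{Q_0}(u)|\lesssim\begin{cases}\delta&\text{if $v$ is finite},\\ \|\alpha\|\,\delta^{1/2}&\text{if $v$ is archimedean}.\end{cases}$$

*Proof.* Put $r=c_v^{-3}$ and $t_0=(t-a)/4$, so that $|t_0|<r$. Recall that $(1+4z)^{\pm1/2}\in1+z\mathbb Z[[z]]$. On the disc $|x-a|<r$, the function $f_0$ has an analytic square root $b(x)$ with $b(a)=b$. So the preimage of this disc in $C^0$ consists of two discs $\mathbb D^\pm$, centred at $p^\pm$.

The preimage in $C$ is an annulus $\mathbb A$, parametrized by
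$$x-a=(\zeta+t_0)^2/\zeta,\qquad y=b(x)(\zeta-t_0^2/\zeta).$$
On it, $\omega_P=(P(x)/b(x))\,d\zeta/\zeta$. Let $\gamma\in\Lambda_v(A)$ be the cycle for which $\omega(\gamma)$ is the residue of $\omega$ on $\mathbb A$. On the circle $|\zeta|=|t_0|$ we have $|x-a|\lesssim\delta$. Hence
$$|\omega_P(\gamma)-P(a)/b|\lesssim\delta|P|.\tag{6}$$
Put $\lambda=\alpha\gamma$. Since $\omega_{P_0}(\lambda)=\omega_{MP_0}(\gamma)$, we obtain
$$|\omega_{P_0}(\lambda)-\beta|\lesssim\delta|M|.\tag{7}$$

Away from $x=a$ we identify the two curves by
$$y=y_0\,(x-a)\Big(1-\frac{4t_0}{x-a}\Big)^{1/2},\qquad\text{so that}\qquad\omega^0_Q=\Big(1-\frac{4t_0}{x-a}\Big)^{1/2}\omega_{(x-a)Q}.\tag{8}$$
This is an isomorphism over $|x-a|\ge r$ if $v$ is finite, and over $|x-a|>2\delta$ if $v$ is archimedean.

**Finite places.** Choose a semistable vertex set of $C^0$ containing the points above the boundary point of the disc $|x-a|<r$. Discard its points inside $\mathbb D^\pm$. What remains is still a semistable vertex set; call its graph $\Gamma^0$.

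Through (8), the same set is a semistable vertex set of $C$. Its graph $\Gamma$ is $\Gamma^0$ with the single additional edge $\mathbb A$, whose length is $2\log(r/|t_0|)\ge(2\log2)/d$. Hence $\|\gamma\|^2\le d$.

Write $\lambda=m\gamma+\sum_{e\subset\Gamma^0}m_e\lambda_e$ with integer coefficients, and put
$$u=\sum_e m_e\lambda_e\in H^1(\Gamma^0,\mathbb Z)=\Lambda_v(B).$$
This is the restriction of $\lambda$ to the isometrically embedded sublattice $H_1(\Gamma^0,\mathbb Z)$. Therefore $\|u\|\le\|\lambda\|\le d\|\alpha\|$.

By (6), $|\omega_{P_0}(\gamma)|\lesssim\delta$. On an edge $e$ of $\Gamma^0$ with coordinate $\zeta_e$, apply (2) to a Gauss norm and to $\partial=\zeta_e\,d/d\zeta_e$. Together with (8), this gives
$$|\operatorname{Res}_e\omega_{P_0}-\operatorname{Res}_e\omega^0_{Q_0}|\lesssim|t_0|/r\lesssim\delta.$$
Integers have absolute value at most $1$, so $|\omega_{P_0}(\lambda)-\omega^0_{Q_0}(u)|\lesssim\delta$. Now apply (7) and (3).

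**Archimedean places.** Lemma 2 and (6) give $\|\gamma\|\lesssim1$. Hence $\|\lambda\|\lesssim\|\alpha\|$.

Let $G_Q$ be the primitive of $\omega^0_Q$ on $\mathbb D^\pm$ that vanishes at $p^\pm$. Let $\chi$ be a smooth cutoff function, equal to $1$ for $|x-a|\le3\delta$ and to $0$ for $|x-a|\ge4\delta$, with gradient $O(1/\delta)$. The closed form
$$\omega'_Q=\omega^0_Q-d(\chi G_Q)$$
vanishes for $|x-a|\le3\delta$. Through (8), we regard it as a closed form on $C$. For $|x-a|\le4\delta$ it is bounded pointwise by $c_v^\kappa|Q|\,|dx|$. In particular $\|\omega'_Q\|\lesssim|Q|$.

Define $u$ by $\omega^0_Q(u)=(2\pi i)^{-1}\int_\lambda\omega'_Q$ for all $Q$. The class $\lambda$ is the sum of a cycle avoiding the annulus and $m_1$ times a loop crossing it once, where $m_1=\pm\lambda\cdot\gamma$. Since $G_Q(p^\pm)=0$, it follows that $\exp(2\pi iu)=m_1[p^+-p^-]$. Moreover $|m_1|\ll\|\lambda\|\|\gamma\|\lesssim\|\alpha\|$.

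By harmonic projection, every closed form $\psi$ satisfies $|\int_\lambda\psi|\ll\|\lambda\|\|\psi\|$. With (5), this gives $\|u\|\lesssim\|\alpha\|$. So $u$ is admissible of the required size.

Finally take $\psi=\omega_{P_0}-\omega'_{Q_0}$. By (8) and (1), integrating with respect to area,
$$\|\psi\|^2\lesssim\int_{|x-a|\ge4\delta}\frac{\delta\,|Q_0(x)|^2}{|f(x)|}+\int_{|x-a|\le4\delta}\Big(1+\frac{|x-a|}{|x-t|}\Big)\lesssim\delta.$$
Thus $|\omega_{P_0}(\lambda)-\omega^0_{Q_0}(u)|\lesssim\|\alpha\|\delta^{1/2}$. We conclude by (7) and (3), since $\ell_v\lesssim\delta^{-1/2}$. ∎

## 5. A lower bound for complex and $p$-adic periods

**Proposition 4.** *Let $v$ be any place of $L$, let $\beta\in L^\times$, and let $u$ be admissible of size at most $U$. If $Z\ge d+H+h(\beta)+\log(2+U)$, then*
$$\log|\beta-\omega^0_{Q_0}(u)|\ge-cZ^\kappa.$$

*Proof.* We may assume that $Z$ is an integer and is large in terms of $g$.

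### Step 1. Reduction to short vectors

By Lemma 1 and (F1), the lattice $\Lambda_v(B)$ has covering radius $\ll Z$. If $v$ is archimedean, choose $u_1$ with $\exp(2\pi iu_1)=[p^+-p^-]$ and $\|u_1\|\ll Z$. If $v$ is finite, put $u_1=0$ and $m_1=0$. In both cases $u-m_1u_1\in\Lambda_v(B)$.

Multiply an orthonormal basis of $\Lambda_v(B)\otimes\mathbb R$ by a large constant times $Z$, and replace each vector by a nearest lattice point. This gives a real basis $u_3,u_4,\dots$ consisting of at most $2g-2$ lattice vectors of norm $\ll Z$. The coordinates of any vector in this basis are bounded by its norm. Round the coordinates of $u-m_1u_1$ to integers $m_3,m_4,\dots$, call the remainder $u_2$, and put $m_2=1$. After padding with zeros, we have
$$u=\sum_{j=1}^{2g}m_ju_j,\qquad\|u_j\|\ll Z,\qquad h(m_j)\ll Z,\qquad u_j\in\Lambda_v(B)\text{ for }j\ge2.$$

Put
$$X=B^{2g},\qquad n=\dim X,\qquad\mathbf u=(u_j)_j,\qquad\eta=\beta^{-1}\sum_jm_j\operatorname{pr}_j^*\omega^0_{Q_0}.$$
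Use the forms $\operatorname{pr}_j^*(x^i\,dx/y_0)$ as coordinates on $\operatorname{Lie}X$. Then $\eta$ is a nonzero linear form of height $\ll Z$. Let $R=([p^+-p^-],0,\dots,0)\in X(L)$ if $v$ is archimedean, and let $R=0$ if $v$ is finite.

By Liouville's inequality for $\beta$, it suffices to prove a lower bound of the required shape for
$$\varepsilon=1-\eta(\mathbf u).$$
We may assume $|\varepsilon|\le1/2$.

### Step 2. Equations for $X$

Embed $X$ in projective space by the fourth power of a symmetric line bundle defining its principal polarization, with origin $(1:0:\dots:0)$. We can choose the following data over $L$, of bounded number and degree, and of height $\ll H$:

1. polynomials expressing the invariant derivatives of the affine coordinates in the chart containing the origin;
2. a complete system of addition laws $\sigma$ of bidegree $(2,2)$, as in [LR];
3. quartic forms representing duplication, together with Nullstellensatz identities showing that they have no common zero on $X$;
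4. coordinates of $R$.

To see the uniformity, note that $X$ and $R$ vary in an algebraic family over the $\mathbb Q$-variety of parameters $(a_1,\dots,a_{2g},b)$. Choose the data at a generic point and spread them out over an affine open set. Then apply noetherian induction to the complement. The coefficients are thus values of finitely many fixed regular functions on locally closed strata, and so have height $\ll H$. Each step is a finite computation in commutative algebra.

By item 3 and Tate's telescoping argument, the canonical metric on $\mathcal O(1)$ at $v$ differs from the sup metric by a factor $e^{O(Z^2)}$. Likewise, the canonical and Weil heights differ by $O(Z)$. Hence $kR$ has a coordinate vector $\mathbf R_k$ over $L$, with one coordinate equal to $1$, of height $\ll(1+k^2)Z$.

Let $\xi(z)=(1,\xi_1(z),\dots)$ be the coordinate vector of $\exp(z)$. Repeated differentiation using item 1 shows that $\xi$ converges and satisfies $|\xi|\le1$ on a polydisc $|z|\le r_0$, where $r_0=e^{-O(Z^2)}$. At finite places we use here that $|k!|^{-1}\le2^k$.

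### Step 3. Theta functions

If $v$ is archimedean, let $\mathbb G=\mathbb C$ with coordinate $s$, and put $\rho=|s|$ and $s_k=2\pi ik$.

If $v$ is finite, let $\mathbb G=\mathbb G_m^{\rm an}$ with coordinate $q$, and put $\rho=|\log|q||$ and $s_k=0$. Near $q=1$ we use the coordinate $s$ with $q=e^s$ and $|s|\le1/4$. On all of $\mathbb G$, the expression $e^{js}$ will mean $q^j$.

In both cases $s\mapsto\exp(s\mathbf u)$ extends to a homomorphism $\mathbb G\to X^{\rm an}$ that sends $s_k$ to $kR$. We claim that the map $(s,w)\mapsto\exp(s\mathbf u)+\exp(w)$ on $\mathbb G\times\{|w|\le r_0\}$ has an analytic, nowhere vanishing coordinate vector $\Theta(s,w)$ with
$$\big|\log|\Theta(s,w)|\big|\ll Z^2(1+\rho)^2.\tag{9}$$

If $v$ is archimedean, take the canonical theta functions. By Step 2, $\log|\Theta|$ is a constant multiple of $\|s\mathbf u+w\|^2$, up to $O(Z^2)$. By (5) we may choose $r_0$ so that $\|w\|\le1$. This gives (9).

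If $v$ is finite, lift the map to the Raynaud extension $\widetilde X$. The image of the polydisc has zero tropicalization, because a bounded subgroup of a real vector space is zero. It has constant reduction, because an affine space has no nonconstant map to a semi-abelian variety. Thus, in the quotient with good reduction, the whole map lands in the residue class of the origin.

By (F5), the pullback of $\mathcal O(1)$ therefore has a trivializing section of canonical norm
$$\exp\big(-2\|\mathbf u\|^2(\log|q|)^2-b_1\log|q|-b_0\big).$$
Multiplying it by a constant and a power of $q$, we may assume $b_0,b_1\in[-1,1]$. Dividing the coordinate sections by this section gives $\Theta$, and Step 2 gives (9).

By (9) and Cauchy's inequality, the derivative of $\xi(s\mathbf u)$ at $s=0$ is at most $e^{cZ^2}$. The matrix $d\xi(0)$ is injective and has height $\ll Z$. Hence
$$|\mathbf u|\le e^{cZ^2}.\tag{10}$$

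### Step 4. A nonzero determinant

Put $E=Z^3$ and $D=Z^{10n}$. For an abelian subvariety $Y\subset X_{\overline L}$, let $\nu(Y)$ be the number of classes modulo $Y$ among the points $kR$ with $0\le k\le E$. Define
$$\mu=\max_{Y:\ \eta|_{\operatorname{Lie}Y}=0}\Big(\frac{D}{\nu(Y)\deg Y}\Big)^{1/\operatorname{codim}Y},\qquad T=\lceil c_1\mu D\rceil,$$
where $c_1$ is a large constant. Taking $Y=0$ gives $\mu\ge Z^6$, and clearly $\mu\le D$. Thus
$$Z^6D\le T\ll D^2.\tag{11}$$

Choose monomials forming a basis of the forms of degree $D$ on $X$. Consider the space of tuples $\mathbf F=(F_0,\dots,F_{D-1})$ of linear combinations of these monomials. Its dimension is $N\asymp D^{n+1}$. For $0\le k\le E$ and each addition law $\sigma$, put
$$\phi_{k,\sigma}(z)=\sum_{j<D}e^{j\eta(z)}F_j\big(\sigma(\mathbf R_k,\xi(z))\big).$$
The derivatives of order at most $T$ of these functions at $z=0$ are linear forms in $\mathbf F$ with coefficients in $L$. We claim that these linear forms have rank $N$.

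Suppose that some $\mathbf F\ne0$ annihilates them all. Then the polynomial $\sum q^jF_j$ is nonzero on $G=\mathbb G_m\times X$. It vanishes to order greater than $T$ along $W=\{(\eta(z),z)\}$ at all the points $(1,kR)$ with $0\le k\le E$.

Philippon's zero estimate [Ph, Théorème 2.1] applies with the set $\mathcal P=\{(1,kR):0\le k\le E/(n+1)\}$. It gives a connected algebraic subgroup $G'\ne G$ such that
$$T^{\operatorname{codim}_W(W\cap\operatorname{Lie}G')}\cdot\#\big((\mathcal P+G')/G'\big)\cdot\deg G'\ll D^{\operatorname{codim}G'}.$$
The implied constant depends only on $n$, on $\deg X$, and on the degree of the addition laws.

We have $G'=\mathbb G_m\times Y$ or $G'=\{1\}\times Y$ for an abelian subvariety $Y$. Put $l=\operatorname{codim}_XY$. There are three cases.

* If $G'=\mathbb G_m\times Y$, then $l\ge1$ and $T^l\ll D^l$.
* If $G'=\{1\}\times Y$ and $\eta|_{\operatorname{Lie}Y}\ne0$, then $T^{l+1}\ll D^{l+1}$.
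* If $G'=\{1\}\times Y$ and $\eta|_{\operatorname{Lie}Y}=0$, then $\mathcal P$ meets at least $\nu(Y)/(n+1)$ cosets. So $T^l\nu(Y)\deg Y\ll D^{l+1}$, which gives $T\ll\mu D$.

Each case is impossible once $c_1$ is large. This proves the claim.

Choose $N$ of the linear forms with determinant $\Delta\in L^\times$. Their coefficients have degree $2D$ in $\mathbf R_k$ and arise from at most $T$ differentiations. By Step 2 and (11), each row has height
$$\ll T(Z+\log T)+DE^2Z\ll TZ.$$
So each entry has absolute value at most $e^{cTZ^2}$ at $v$, and Liouville's inequality gives
$$\log|\Delta|\ge-cNTZ^2.\tag{12}$$

### Step 5. A large subspace with many zeros

We now work over $\mathbb C_v$. For $w\in\ker\eta$ with $|w|\le r_0$, put
$$\Psi(s,w)=\sum_{j<D}e^{js}F_j(\Theta(s,w)).$$
We claim that there are an even integer $S\gg T$ and a subspace $\mathcal K$ of dimension at least $N/2$ with the following property. For $\mathbf F\in\mathcal K$ and $0\le k\le E$, all derivatives of $\Psi$ at $(s_k,0)$ of order less than $S$ in $s$ and at most $T$ in $w$ vanish.

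Let $Y$ attain the maximum defining $\mu$, and put $l=\operatorname{codim}Y$. Write $\ker\eta=\operatorname{Lie}Y\oplus W'$, so that $\dim W'=l-1$. For each $\sigma$, expand
$$\sum_je^{js}F_j\big(\sigma(\mathbf x,\xi(s\mathbf u+w'))\big)$$
as a power series in $s$ and $w'\in W'$. Its coefficients are forms of degree $2D$ in $\mathbf x$. Require the coefficients of order less than $S$ in $s$ and at most $T$ in $w'$ to vanish on each of the $\nu(Y)$ cosets $kR+Y$.

By Riemann–Roch on $Y$, the number of linear conditions on $\mathbf F$ is
$$\ll S\,T^{l-1}\,\nu(Y)\deg(Y)\,D^{n-l}\ll\frac ST\,D^{n+1}\ll\frac ST\,N.$$
The middle inequality uses $T\ll\mu D$ and $\mu^l\nu(Y)\deg Y=D$. So we can choose an even $S\gg T$ for which there are at most $N/2$ conditions. Let $\mathcal K$ be their solution space.

To verify the claimed vanishing, choose $\sigma$ nonzero at $(kR,0)$. Substitute for $\mathbf x$ a local coordinate vector of $kR+\exp(w'')$, with $w''\in\operatorname{Lie}Y$. Since $e^{js_k}=1$, the series above becomes a local unit times $\Psi(s_k+s,w'+w'')$. This proves the claim.

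### Step 6. The determinant is too small

Let $\mathbf F\in\mathcal K$ with $|\mathbf F|\le1$. For fixed $w\in\ker\eta$ with $|w|\le r_0$, write
$$\Psi(s,\zeta w)=\sum_{i\ge0}\Psi_i(s,w)\zeta^i.$$
For $\rho\le100E$, estimates (9) and (11) give
$$|\Psi_i|\le\exp(cDZ^2E^2)\le\exp(cTZ^2).$$
For $i\le T$, the function $\Psi_i$ has a zero of order at least $S$ at each $s_k$.

If $v$ is archimedean, divide $\Psi_i$ by $\prod_{k=0}^E(s-s_k)^S$ and apply the maximum principle on $|s|\le100E$. If $v$ is finite, divide it by $(q-2+q^{-1})^{S/2}$ and apply the maximum principle on $e^{-E}\le|q|\le e^E$. In either case,
$$|\Psi_i(s_k+s,w)|\le\exp(cTZ^2-SE/2)\qquad(i\le T,\ |s|\le1/4).\tag{13}$$

Write $z=s\mathbf u+w$, where $s=\eta(z)/\eta(\mathbf u)$ and $w\in\ker\eta$. By (10), there is $r_1=e^{-O(Z^2)}\le r_0$ such that $|z|\le r_1$ implies $|s|\le1/4$ and $|w|\le r_0$. On this polydisc,
$$\sigma(\mathbf R_k,\xi(z))=\theta(z)\,\Theta(s_k+s,w)$$
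for an analytic scalar function $\theta$. By (9) and Step 2, $|\theta|\le e^{cZ^8}$, so $|\theta|^D\le e^{cTZ^2}$. Since $\eta(z)=(1-\varepsilon)s$, we also have
$$\big|\phi_{k,\sigma}(z)-\theta(z)^D\Psi(s_k+s,w)\big|\le|\varepsilon|\,e^{cTZ^2}.\tag{14}$$

Suppose now that $|\varepsilon|\le e^{-TZ^3}$. Restrict to a line $\zeta\mapsto\zeta z$ with $|\zeta|\le1$. The terms $\Psi_i\zeta^i$ with $i>T$ do not affect the Taylor coefficients of order at most $T$. We have $SE\gg TZ^3$. So (13), (14) and Cauchy's inequality show that the homogeneous parts of $\phi_{k,\sigma}$ of degree at most $T$ are bounded by $\exp(-TZ^3/c)$ on $|z|\le r_1$.

Passing to partial derivatives at $0$ costs a factor at most $(T/r_1)^T\le e^{cTZ^2}$. Since $Z$ is large, every linear form of Step 4 is therefore at most $\exp(-TZ^3/c)$ at $\mathbf F$.

Choose an orthonormal basis of $\mathbb C_v^N$ containing a basis of $\mathcal K$. In the finite case this means a basis over the valuation ring. The change of basis preserves $|\Delta|$, and at least $N/2$ of the new columns satisfy the bound just proved. Hence
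$$\log|\Delta|\le-NTZ^3/c+O(NTZ^2).$$
This contradicts (12) for large $Z$. Thus $\log|\varepsilon|>-TZ^3\ge-cZ^{20n+3}$. ∎

## 6. Proof of Theorem C

Take $\alpha$, $a$ and $\beta$ from §3, and put $\delta_v=|t-a|_v$. By the product formula,
$$h(t)\le\sum_vw_v\log^+(1/\delta_v)+O(H).$$
We divide the places into three classes.

**Places with $\delta_v\ge c_v^{-6}$.** These contribute at most $6\sum_v w_v\log c_v\ll H$.

**Remaining places with $c_v=1$.** These places are finite, and $C^0$ has good reduction at them. So $\Lambda_v(B)=0$, and Proposition 3 gives $|\beta|_v\le\delta_v$. Since $\beta\ne0$, they contribute at most $h(\beta)\ll\mathfrak h$.

**Remaining places with $c_v>1$.** Here $c_v\ge2^{1/d}$, so the total weight of these places is $\ll dH$. Also $\log c_v\ll dH$. By (4), Proposition 4 applies to the vector $u$ of Proposition 3 with $Z\ll d\mathfrak h$. Comparing the two propositions gives $\log(1/\delta_v)\ll(d\mathfrak h)^\kappa$.

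Altogether,
$$h(t)\ll\big(d\,(H+\log d+\log(2+h(t)))\big)^\kappa.$$
Any fixed power of $\log(2+h(t))$ is $\ll(2+h(t))^{1/2}$. Therefore $h(t)\ll(dH)^\kappa$, with a larger $\kappa$. Since $d\ll[K(t):\mathbb Q]$, this proves Theorem C. ∎

## 7. Proofs of Theorems A and B

Assume $g\ge3$. The monodromy group of the pencil is Zariski dense in $\mathrm{Sp}_{2g}$. Indeed, it surjects onto $\mathrm{Sp}_{2g}(\mathbb F_\ell)$ for all odd primes $\ell$, by the theorem of Yu and Hall [Ha] used in [EEHK].

For a symmetric complex $g\times g$ matrix $\tau$, let $F_\tau\subset\mathbb C^{2g}$ be the corresponding Lagrangian subspace. For $\tau$ in Siegel space, the endomorphisms of the associated abelian variety are the integer matrices that preserve $F_\tau$.

**Lemma 5.** *Let $m$ be a real non-scalar $2g\times2g$ matrix. At each of its points in Siegel space, the variety $\{\tau:mF_\tau\subset F_\tau\}$ has codimension at least $g-1\ge2$.*

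*Proof.* In an orthonormal basis of $F_\tau$ and the conjugate basis of $\overline{F_\tau}$, we have $m=\operatorname{diag}(U,\overline U)$, where $U$ is not a real scalar. Tangent vectors to the variety are symmetric matrices $S$ with $SU=\overline US$.

Transposing shows that the same equation holds for $U^*$, and hence for $U\pm U^*$. So we may assume that $U$ is either Hermitian and non-scalar, or skew-Hermitian and nonzero. Diagonalize $U$ unitarily, with eigenvalues $\lambda_i$. The equations become $(\lambda_j-\overline{\lambda_i})S_{ij}=0$.

In the Hermitian case, at least $g-1$ pairs $i<j$ have $\lambda_i\ne\lambda_j$. In the skew-Hermitian case, say $\lambda_1\ne0$. Then $S_{11}=0$, and for each $j>1$ one of the equations $S_{1j}=0$, $S_{jj}=0$ occurs. ∎

Let $\mathfrak F$ be Siegel's fundamental domain. Let $\Sigma_f(N)$ be the set of $t$ such that $A_t$ has a period matrix $\tau\in\mathfrak F$ for which $F_\tau$ is preserved by a non-scalar integer matrix with entries of size at most $N$. Then $\Sigma_f=\bigcup_N\Sigma_f(N)$.

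**Lemma 6.** *For every squarefree $f\in\mathbb C[x]$ of degree $2g$ and every $N\geq 1$, we have $\#\Sigma_f(N)\le c(g,\varepsilon)N^\varepsilon$.*

*Proof.* Let $\mathcal Z_f$ be the set of pairs $(m,t)$ such that $m$ is real and non-scalar and preserves $F_\tau$ for some period matrix $\tau\in\mathfrak F$ of $A_t$. The map $\mathfrak F\to\mathcal A_g(\mathbb C)$ is definable in $\mathbb R_{\rm an,exp}$ [PS]. So the sets $\mathcal Z_f$ form a definable family with parameter $f$.

We use Habegger and Pila's version of the Pila–Wilkie theorem [HP, Corollary 7.2]. It provides a constant $c(g,\varepsilon)$, independent of $f$, with the following property. If the asserted bound fails, then $\mathcal Z_f$ contains a continuous path $(m(s),t(s))$ with $m(s)$ semialgebraic and $t(s)$ nonconstant.

Suppose such a path exists. The complex Zariski closure $\mathcal M$ of the path $m(s)$ has dimension at most $1$. Consider the algebraic set
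$$I=\{(m,\tau):m\in\mathcal M,\ mF_\tau\subset F_\tau\}.$$
For each $s$, choose a period matrix $\tau(s)$ as in the definition of $\mathcal Z_f$. By Lemma 5, every component of $I$ through $(m(s),\tau(s))$ has dimension at most $1+g(g+1)/2-2$. So all the $\tau(s)$ lie on a single algebraic hypersurface.

The path $t(s)$ takes uncountably many values, while the period matrices of the pencil are given by countably many local holomorphic branches. Hence one branch lies identically on this hypersurface, and so do all its analytic continuations. The hypersurface thus contains a monodromy orbit. This is impossible, since the monodromy group is Zariski dense in $\mathrm{Sp}_{2g}$. ∎

In particular, $\Sigma_f$ is countable. It is stable under the automorphisms of $\mathbb C$ that fix the coefficients of $f$. Hence every $t\in\Sigma_f$ is algebraic over the field generated by those coefficients.

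### Proof of Theorem B

Put $\Xi=[K:\mathbb Q](1+h(f))$, and let $t\in\Sigma_f$ have degree at most $e$ over $K$. With $L$ and $d$ as in §3, Theorem C and (F1) give $d\,h_{A_t}\ll(e\Xi)^\kappa$. By (F2), there is $\alpha\in\operatorname{End}(A_t)\setminus\mathbb Z$ with $\|\alpha\|\ll(e\Xi)^\kappa$.

Let $\tau\in\mathfrak F$ be a period matrix of $A_t$, and let $y$ be the largest diagonal entry of $\operatorname{Im}\tau$. By reduction theory, the Gram matrix of the Riemann form and its inverse have entries $\ll y$, and some nonzero period has squared length $\ll1/y$. So (F3) gives $y\ll d\,h_{A_t}$. The integer matrix of $\alpha$ therefore has entries $\ll y\|\alpha\|\ll(e\Xi)^\kappa$. Lemma 6 now gives
$$\#\{t\in\Sigma_f:[K(t):K]\le e\}\ll_{g,\varepsilon}(e\Xi)^\varepsilon.\tag{15}$$

If $t\in\Sigma_f$ has degree exactly $e$, then all its $e$ conjugates are counted in (15). Taking $\varepsilon=1/2$ gives $e\ll\Xi$. So every element of $\Sigma_f$ has degree $\ll\Xi$ over $K$. Applying (15) once more gives $\#\Sigma_f\ll_{g,\varepsilon}\Xi^{2\varepsilon}$. ∎

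### Proof of Theorem A

After an affine change of $x$ and $t$, we may assume that $f$ is monic with $a_1=0$ and $a_2=1$. If all its roots are algebraic, Theorem B applies.

Otherwise, let $V$ be the smooth locus of the $\overline{\mathbb Q}$-Zariski closure of $\mathbf a=(a_1,\dots,a_{2g})$ in the space of tuples with distinct entries. Then $\dim V\ge1$. Put
$$\mathcal W=\{(\mathbf a',t):\mathbf a'\in V,\ t\ne a_i'\text{ for all }i\}.$$
The period map $\mathcal W\to\mathcal A_g$ has finite fibres, by Torelli's theorem and the normalization of the roots. By monodromy, its generic Mumford–Tate group is $\mathrm{GSp}_{2g}$.

Each $t\in\Sigma_f$ is algebraic over $\overline{\mathbb Q}(\mathbf a)$. So the $\overline{\mathbb Q}$-Zariski closure of $(\mathbf a,t)$ is a divisor $\mathcal D_t\subset\mathcal W$ dominating $V$. Each such divisor arises from only finitely many $t$.

The Jacobian at a very general point of $\mathcal D_t$ has an endomorphism outside $\mathbb Z$. By Lemma 5, $\mathcal D_t$ is then a component of the preimage of a special subvariety of $\mathcal A_g$ of codimension at least $2$. Since $\mathcal D_t$ has codimension $1$, it is an atypical special subvariety of $\mathcal W$. Its image under the period map has positive dimension.

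The geometric Zilber–Pink theorem of Baldi, Klingler and Ullmo [BKU, Theorem 3.1] implies that, when the generic adjoint Mumford–Tate group is simple, the atypical special subvarieties of positive period dimension are not Zariski dense. Hence there are only finitely many divisors $\mathcal D_t$, and $\Sigma_f$ is finite. ∎
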